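\documentclass[10pt,a4paper]{article}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\spa}{\mathsf{span}}
\newcommand{\out}{\mathsf{out}}
\newcommand{\inn}{\mathsf{in}}
\newcommand{\hd}{\mathsf{head}}
\newcommand{\tl}{\mathsf{tail}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}

\title{Edge-disjoint paths in infinite digraphs with matroid constraints on the ingoing and outgoing edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
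\noindent We prove the Erd\H{o}s--Menger theorem for digraphs of any cardinality in which both the ingoing and the outgoing edges of every vertex are constrained by finitary matroids. This confirms two conjectures of Jo\'o, and it is new already for countable digraphs. The proof does not use the theorem of Aharoni and Berger, which is a special case. Its main tool is the fact that contracting the edges of an elementary submodel creates no hindrance.
\end{abstract}

\section{Introduction}
\subsection{Basic notions}
Digraphs may have parallel edges and any cardinality. A \emph{trail} is a finite, nonempty directed walk without repeated edges, and a \emph{path} is a trail without repeated vertices. We write $\inn(X)$ and $\out(X)$ for the sets of edges entering and leaving a vertex set $X$, and $A(\cW)$ for the edge set of a system $\cW$ of trails.

Our matroids are \emph{finitary}, that is, their circuits are finite. A set is \emph{independent over} $Z$ if it is independent after the contraction of $Z$, and $r(Y|Z)$ is the rank of $Y$ after this contraction. The fundamental circuit of $g$ in an independent set $I$ is $C(g,I)$. We often use that an independent set spanned by $Y$ has at most $|Y|$ elements. From set theory we need the basic facts about elementary submodels \cite{soukup} and about clubs and stationary sets in $[H]^{<\kappa}$ \cite[Chapter 8]{jech}.

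\subsection{Background and Motivation}
Several theorems on edge-disjoint paths in finite digraphs fail for infinite ones. By a construction of Aharoni and Thomassen \cite{at}, Edmonds' branching theorem is among them. Jo\'o \cite{backforth} showed that no finite edge-connectivity guarantees even an $s\to t$ path and a $t\to s$ path that are edge-disjoint. For one ordered pair of terminals, however, Menger's theorem survives in the structural form conjectured by Erd\H{o}s.

\begin{thm}[R. Aharoni, E. Berger \cite{ab}]\label{AB}
For any distinct vertices $s,t$ of a digraph there is a system of edge-disjoint $s\to t$ paths and a choice of one edge from each, such that the chosen edges meet every $s\to t$ path.
\end{thm}

It is natural to ask how much of the theory of one pair of terminals survives with it. In finite digraphs Menger's theorem is part of the polymatroidal max-flow min-cut theorem of Lawler and Martel \cite{lm} and Hassin \cite{hassin}, which allows constraints on the ingoing and on the outgoing edges of every vertex. The following infinite version is known.

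\begin{thm}[A. Jo\'o \cite{joomenger}]\label{Joo}
Let $s\neq t$ be vertices of a countable digraph, and let $M=\bigoplus_v M_v$, where $M_v$ is a finitary matroid on $\inn(v)$. Then there is a system $\mathcal P$ of edge-disjoint $s\to t$ paths with $M$-independent edge set, and a set $C$ of one edge from each path, such that $\spa_M(C)$ meets every $s\to t$ path.
\end{thm}

In the last section of \cite{joomenger} Jo\'o conjectured that countability can be omitted, and that constraints can be put on the outgoing edges too. We prove both at once. As he observed, the second conjecture contains Nash-Williams' Matroid Intersection Conjecture for finitary matroids \cite{az}, which is the case of a digraph with two vertices. Jo\'o proved this case for countable matroids \cite{joocountable}. Proofs for larger matroids are claimed in the preprints \cite{pre1,pre2}. We use none of these results.

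Waves and hindrances are due to Aharoni and his coauthors \cite{ab,az}, and our augmentations are those of \cite{lm}. In Section \ref{sec:countable} we adapt an idea of \cite{joocountable}: the region reachable from an edge that is never spanned eventually stops being disturbed. The vertices that are needed stationarily often in Section \ref{sec:models} are the popular vertices of \cite{ans,ab}; a matroidal version of that technique was sought in \cite{wasteful}. Proposition \ref{absorb} is modelled on the way a Morley sequence determines a canonical base in stability theory, and the induction in Section \ref{sec:end} follows the pattern of Davies trees.

\section{Main result}

\begin{thm}\label{main}
Let $D=(V,A)$ be a digraph and $s\ne t\in V$. Let $M=\bigoplus_v M_v$ and $N=\bigoplus_v N_v$, where $M_v$ is a finitary matroid on $\inn(v)$ and $N_v$ is a finitary matroid on $\out(v)$. Then there are a system $\mathcal P$ of edge-disjoint $s\to t$ paths, a set $X$ with $s\in X\subseteq V-t$ and a partition $\out(X)=C_M\cup C_N$ such that
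\begin{enumerate}[nosep]
\item $A(\mathcal P)$ is independent in both $M$ and $N$,
\item $A(\mathcal P)\cap\inn(X)=\varnothing$,
\item $A(\mathcal P)\cap C_M$ spans $C_M$ in $M$, and $A(\mathcal P)\cap C_N$ spans $C_N$ in $N$.
\end{enumerate}
\end{thm}

By the second condition, every path of $\mathcal P$ has exactly one edge in $\out(X)$. Thus Theorem \ref{AB} is the case of free matroids. For free $N$ we obtain Theorem \ref{Joo} in all cardinalities.

\subsection{Networks and waves}
A \emph{network} $\cN$ consists of a digraph $(V,A)$, vertices $s\neq t$, a division of $A$ into \emph{head edges} and \emph{tail edges}, and a matroid $K$ on $A$. A \emph{part} is the set of head edges with a given head, or the set of tail edges with a given tail. We require the following.
\begin{itemize}[nosep]
\item $K$ is the direct sum of its restrictions to the parts.
\item No edge enters $s$ or leaves $t$.
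\item The edges leaving $s$, called \emph{source edges}, are tail edges. The edges entering $t$ are head edges.
\end{itemize}
Reversing the edges, and exchanging the two types and the two terminals, gives a network $\cN^{\mathrm{op}}$. In $\cN/Z$ the edges of $Z$ are deleted from the digraph and contracted in $K$. A \emph{token} at $v\neq s,t$ is an added source edge $sv$ that is a coloop of $K$.

A \emph{cut} is a set $X$ with $s\in X\subseteq V-t$. A \emph{flow} is a set of edge-disjoint trails starting at $s$. It is \emph{independent} if its edge set is. Theorem \ref{main} follows from the next statement.

\begin{prop}\label{normal}
Every network has a cut $X$ and an independent flow of $s\to t$ trails that has no edge in $\inn(X)$ and whose edges in $\out(X)$ span $\out(X)$.
\end{prop}

Indeed, delete from $D$ the loops and the edges entering $s$ or leaving $t$. Subdivide every other edge $e$ by a vertex $x_e$ into a tail edge followed by a head edge. Put $N$ on the first halves and $M$ on the second halves, and apply Proposition \ref{normal}. Shorten the trails to paths; no edge of $\out(X)$ is lost, since none enters $X$. Then take the cut $X\cap V$, and let $C_M$ consist of the edges $e$ leaving it with $x_e\in X$.

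Consider a flow all of whose edges have their tails in a cut $X$. Its edges in $\out(X)$ are its \emph{exits}, and the others are \emph{inner}. A trail ending at a vertex $u\in X$ is a \emph{dead end} at $u$. The flow is an \emph{$X$-flow} if its inner edges are independent over $\out(X)$. It is \emph{saturating} if, in addition, its exits span $\out(X)$. If $\cW$ is a saturating $X$-flow, we call both $(X,\cW)$ and $X$ a \emph{wave}. For example, $\{s\}$ is a wave. A wave with a dead end is a \emph{hindrance}, and a network without hindrances is \emph{unhindered}. A \emph{solution} is an independent flow of $s\to t$ trails that spans $\out(s)$.

\begin{rem}\label{easy}
Let $(X,\cW)$ be a wave.
\begin{enumerate}[label=(\alph*),nosep]
\item We can make $\cW$ independent by deleting superfluous exits. The tail exits at $u\in X-s$ can be replaced by any spanning subset of $\out(X)$ in that part which has at most as many elements. At $s$ there is no bound on the number.
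\item If $\cW$ does not span a source edge, then adding that edge as a trail gives a hindrance.
\item If infinitely many trails $Q_0,Q_1,\dots$ of $\cW$ meet $u\in X-s$, then $X$ has a saturating flow with a dead end at $u$. To see this, cut each $Q_n$ at $u$ and attach the second piece of $Q_n$ to the first piece of $Q_{n+1}$.
\end{enumerate}
By (a), an unhindered network remains unhindered if we contract a source edge or delete a token.
\end{rem}

\begin{lem}\label{union}
Let $(X_i,\cW_i)$ $(i<\xi)$ be waves. Put $X=\bigcup_i X_i$ and define the blocks $B_i=X_i\setminus\bigcup_{j<i}X_j$. There is a saturating $X$-flow that contains
\begin{enumerate}[label=(\alph*),nosep]
\item for every $i$, all head exits of $\cW_i$ with tail in $B_i$ and head outside $X$,
\item all trails of $\cW_0$ that are dead ends or end with a head edge of $\out(X)$.
\end{enumerate}
This remains true if source edges are allowed to be head edges.
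\end{lem}
\begin{proof}
Put $I_i=A(\cW_i)$. We choose an edge set $J$ part by part. To each $e\in J$ with tail $u\in B_i-s$ we assign, injectively, an edge $e'\in I_i$ with tail $u$.

\emph{Tail edges at $u\in B_i$.} For each $j\geq i$ take the edges of $I_j$ from $u$ to $B_j$. Take also a base of the edges of $\out(X)$ in this part. If some edge is taken for $j$, then the edges taken for larger indices, and those of $\out(X)$, lie in $\out(X_j)$. Considering the least $j$ occurring in a circuit, we see that the chosen inner edges are independent over $\out(X)$. For the edges taken for $j=i$ put $e'=e$. The others form an independent subset of $\out(X_i)$, so we can assign distinct tail exits of $\cW_i$ to them.

\emph{Head edges at $v$.} Let $j$ range over the indices below $i$ if $v\in B_i$, and over all indices if $v\notin X$. Let $T$ consist of the head edges of $I_j$ from $B_j$ to $v$, for all these $j$. By induction on $j$, the set $T$ spans every head edge from $B_j$ to $v$. If $v\notin X$, take $T$. If $v\in B_i$, let $H$ and $G$ be the sets of head edges of $I_i$ entering $v$ from $B_i$ and from earlier blocks, respectively. Take $H$ and a base $T'$ of $T$ over $H$. Since $G$ is independent over $H$ and spanned by $T$, there is an injection $G\to T'$. For all head edges put $e'=e$.

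For $e\in J$ with tail in $B_i-s$, let $d$ be the edge before $e'$ on its trail in $\cW_i$. The \emph{predecessor} of $e$ is the image of $d$ in $T'$ if $d\in G$, and is $d$ otherwise. It belongs to $J$, and distinct edges have distinct predecessors. On passing to the predecessor, either the block of the tail decreases, or we move backwards on a trail of $\cW_i$. Hence $J$ splits into finite and infinite walks starting at $s$. The finite ones form the required flow.
\end{proof}

In particular there is a largest wave. For a cut $X$ we define a network $\cN^X$ as follows. Delete the edges with head in $X$, contract in $K$ the head edges of $\out(X)$, and merge $X$ into $s$. At each $v\notin X+t$ add as many tokens as the rank of the contracted edges entering $v$.

\begin{lem}\label{quot}
\begin{enumerate}[label=(\alph*),nosep]
\item $\cN^X$ has a solution if and only if $V\setminus X$ is a wave of $\cN^{\mathrm{op}}$.
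\item Let $(X,\cW)$ be a wave with $\cW$ independent, and let $\cN^X$ have a solution. Then Proposition \ref{normal} holds with the cut $X$. If $\cW$ spans $\out(s)$ and has no dead end, then $\cN$ has a solution.
\item If $X$ is the largest wave, then $\cN^X$ is unhindered.
\end{enumerate}
\end{lem}
\begin{proof}
The tokens at $v$ correspond to the elements of any base of the head edges of $\out(X)$ entering $v$. So both statements in (a) say that some base of $\out(X)$ can be continued to $t$, outside $X$, by edge-disjoint trails with independent union.

Any independent flow of $\cN^X$ can be prefixed by $\cW$. A token is replaced by a trail of $\cW$ ending at the same vertex with a head exit. Any other first edge takes the place of a tail exit of $\cW$ with the same tail, unless that tail is $s$. We keep the trails of $\cW$ ending at $t$. The result is independent. For a solution these replacements can be made bijectively, which gives (b). From a hindrance of $\cN^X$ we would get a wave properly containing $X$, which gives (c).
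\end{proof}

It remains to prove that every unhindered network has a solution.

\subsection{Augmentations}
For an independent set $I$ and $P\subseteq I$, let $\Gamma(I,P)$ be the digraph on $V-s$ with the following arcs.
\begin{enumerate}[label=(A\arabic*),nosep]
\item $\tl(g)\to\hd(g)$ for $g\notin\spa(I)$.
\item $\hd(h)\to\tl(h)$ for $h\in P$.
\item $\tl(g)\to\tl(h)$ for head edges $g\in\spa(P)\setminus P$ and $h\in C(g,P)-g$.
\item $\hd(h)\to\hd(g)$ for tail edges $g\in\spa(P)\setminus P$ and $h\in C(g,P)-g$.
\end{enumerate}
Put $\Gamma(I)=\Gamma(I,I)$. To \emph{augment} along a shortest $x\to y$ path of $\Gamma(I,P)$, we add the edges $g$ and delete the edges $h$ of its arcs.

\begin{prop}\label{aug}
An augmentation keeps $I$ independent. It moves one unit of excess (in-degree minus out-degree) from $x$ to $y$. The exchanges \textup{(A3)} and \textup{(A4)} alone do not change $\spa(P)$.
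\end{prop}
\begin{proof}
Each arc moves a unit of excess from its first vertex to its second. Let $(g_1,h_1),(g_2,h_2),\dots$ be the exchanges in one part, in the order of the path. As there are no shortcuts, for $i<j$ we have $h_j\notin C(g_i,P)$ in a head part and $h_i\notin C(g_j,P)$ in a tail part. So the exchanges can be done one by one, backwards or forwards respectively, without affecting the circuits still to be used. Finally, a part receives at most one edge through (A1), and that edge is not spanned by $I$.
\end{proof}

If $I$ is the edge set of a flow with a trail ending at $x$, then only finitely many trails are affected. After discarding closed trails we obtain a flow with the same end vertices, except that one trail ends at $y$ instead of $x$.

We need one more observation. Suppose that the independent flow $\cW$ spans $\out(s)$, and that no arc of $\Gamma(A(\cW))$ leaves the set $R\subseteq V\setminus\{s,t\}$. Then no edge of $\cW$ enters $R+s$, and each edge of $\out(R+s)$ is spanned by edges of $\cW$ leaving $R+s$. Hence
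\begin{equation}\label{closed}
\text{the trails of $\cW$, stopped when they leave $R+s$, form a saturating $(R+s)$-flow.}
\end{equation}

We call a wave $(X,\cW)$ a \emph{core} if it has the following two properties.
\begin{enumerate}[label=(C\arabic*),nosep]
\item At every vertex of $X-s$ some saturating $X$-flow has a dead end.
\item Every head edge of $\out(X)$ can be derived from the exits of $\cW$ in finitely many steps of the form ``from $J-y$ derive $y$'', where $J\ni y$ is a circuit consisting of head exits of some saturating $X$-flow.
\end{enumerate}

\begin{lem}\label{core}
Every dead end of a wave is a dead end of some core. If a circuit $J$ consists of head exits of a wave, then the trails ending in $J$ are trails of some core, and the edges of $J$ are exits of it.
\end{lem}
\begin{proof}
Let $(X,\cW)$ have a dead end at $p$. We may assume that $\cW$ is independent and spans $\out(s)$. Let $R$ be the set of vertices reachable from $p$ in $\Gamma(A(\cW))$. No arc leaves $X$, so $R\subseteq X$, and \eqref{closed} gives a wave $R+s$ with the same dead end. Augmenting along a shortest path from $p$ to $x\in R$ moves the dead end to $x$. It changes the exits only by exchanges (A3), which preserve their span. This gives (C1).

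Let $g$ be a head edge of $\out(R+s)$, and augment along the successive initial segments of a shortest path from $p$ to $\tl(g)$. Whenever an exit $g_i$ is about to be added, the current flow has a dead end at $\tl(g_i)$. Appending $g_i$ to it gives a saturating flow with a circuit through $g_i$ among its exits. So $g_i$ is derived from the previous exits. At the end the same applies to $g$, if it is not already an exit. This gives (C2).

For the second statement pick $g\in J$. Make the flow independent so that $J-g$ is kept and $g$ is deleted, and take $p=\tl(g)$. The tails of $J$ lie in $R$ by (A3). Finally put $g$ back.
\end{proof}

\begin{lem}\label{unit}
Let $\cN$ be unhindered. Let $\cW$ be an independent flow with all tails in a cut $X$ and with a dead end. Let $d$ be the rank of $\out(X)$ over the exits of $\cW$. Then $d\neq0$, and if $d=1$, then $X$ is a wave.
\end{lem}
\begin{proof}
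If $d=0$, then $(X,\cW)$ is a hindrance. Let $d=1$. We may add one-edge trails so that $\cW$ spans $\out(s)$. By \eqref{closed}, some vertex outside $X$ is reachable from the dead end. Augment along a shortest path to such a vertex. Only its last arc leaves $X$, and this arc is of type (A1) or (A4). So one more exit is added than deleted, and the new exits span $\out(X)$.
\end{proof}

\subsection{Countable networks}\label{sec:countable}
For a finite independent flow $\Phi$, we obtain $\cN_\Phi$ from $\cN/A(\Phi)$ by adding a token at the end of each trail of $\Phi$ that does not end at $t$. A flow of $\cN_\Phi$ can be attached to $\Phi$ by replacing tokens with trails.

\begin{prop}\label{commit}
Let $\cN$ be unhindered, let $(X,\cW)$ be a wave with $\cW$ independent, and let $Q$ be an initial segment of a trail of $\cW$. If the last edge of $Q$ is a tail exit, assume that $X$ is the largest wave. Then $\cN_{\{Q\}}$ is unhindered, and $X$ is a wave in it.
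\end{prop}
\begin{proof}
What remains of $\cW$, with the new token, shows that $X$ is a wave. Suppose that $\cN_{\{Q\}}$ has a hindrance. By Lemma \ref{union} it has one on a cut $X'\supseteq X$. Make its flow independent, add the token as a trail if it is unused, and attach the flow to $Q$.

Apply Lemma \ref{unit} to the resulting flow of $\cN$. The set $\out(X')$ is spanned by the exits and the edges of $Q$. The edges of $Q$ inside $X$ are independent over $\out(X)$, so they are not needed for this. Hence $d=0$, unless the last edge of $Q$ is a tail edge of $\out(X)\setminus\out(X')$, and then $d\leq1$. The first case is impossible. In the second, $X'$ is a wave properly containing the largest one.
\end{proof}

\begin{lem}\label{step}
If $\cN$ is unhindered and $f$ is not a source edge, then there is a finite independent flow $\Phi$ such that $\cN_\Phi/f$ is unhindered.
\end{lem}
\begin{proof}
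If $f$ becomes used or spanned by $\Phi$, then contracting it has no effect, and we are done. Let $X$ be the largest wave and $\cW$ an independent saturating $X$-flow.

Suppose that $f$ is a tail edge with tail $u\in X$. By Remark \ref{easy}(c), the tail edges of $\out(X)$ at $u$ have finite rank. If this rank is positive, apply Proposition \ref{commit} to a trail ending with a tail exit at $u$. For the largest wave of the new network the rank is smaller. Repeating this, we may assume that the part of $f$ contains no tail exit.

If $\cW$ spans $f$, apply Proposition \ref{commit} to finitely many initial segments that end in the part of $f$ and together span $f$. Otherwise $X$ is also a wave of $\cN/f$. If $\cN/f$ had a hindrance, it would have one with an independent flow on a cut $X'\supseteq X$. In $\cN$ this flow has $d\leq1$. By Lemma \ref{unit}, $d=1$ and $X'=X$. But $d=1$ means that $\out(X)$ spans $f$, and then so does $\cW$.
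\end{proof}

A \emph{state} is a triple $(P,\cQ,L)$ with the following properties.
\begin{itemize}[nosep]
\item $P$ is a finite edge set with excess $0$ at all vertices other than $s,t$.
\item $\cQ$ is a finite flow edge-disjoint from $P$, and $I=P\cup A(\cQ)$ is independent.
\item $L\supseteq I$ is a flat of finite rank, and $I$ spans the source edges in $L$.
\item The \emph{rest} $\cN_{\cQ}/L$ is unhindered.
\end{itemize}

\begin{lem}\label{key}
If $\cN$ is countable and unhindered and $e_0$ is a source edge, then there is a state with $e_0\in\spa(P)$.
\end{lem}
\begin{proof}
For a state, let $\Gamma$ be the digraph $\Gamma(I,P)$ formed with the edges of $L$ only. An edge $g\notin\spa(P)$ is a \emph{start} if it is an edge of $\cQ$, a tail edge spanned by $I$, or a source edge. Let $R(g)$ be the set of vertices reachable from $\hd(g)$ in $\Gamma$.

A start with $t\in R(g)$ can be \emph{served} as follows. First we make $g$ an edge of $\cQ$. If $g\notin\spa(I)$, add it as a new trail and replace $L$ by $\spa(L+g)$. If $g\in\spa(I)\setminus I$, then $C(g,I)$ contains an edge $h$ of some trail of $\cQ$; put $g$ in the place of $h$. Neither operation changes $\Gamma$. Now augment along a shortest path from $\hd(g)$ to $t$, move the trail of $g$ up to $g$ into $P$, and discard the remainder of that trail. The result is a state with $g\in P$, since the rest changes only by the loss of a token or the contraction of a source edge.

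Enumerate the edges and begin with the empty state. In stage $n$ we first apply Lemma \ref{step} to the rest and the $n$th edge, if this edge is still present and is not a source edge. We attach the new flow to $\cQ$, and enlarge $L$ by its edges and the $n$th edge. Call the resulting state $(P_n,\cQ_n,L_n)$, and define $I_n$ and $R_n(g)$ accordingly. Then we serve one start, if possible. We choose it so as to minimise its index plus the number of times it has been served.

Suppose that no $P_n$ spans $e_0$. Call an edge \emph{frozen} if it is a start at all large stages; $e_0$ is frozen. A frozen edge $g$ is served only finitely often. By the choice rule, it is a start that cannot be served at any stage from some $n_g$ on. Let $R_n$ be the union of the sets $R_n(g)$ over the frozen $g$ with $n_g\leq n$. No arc leaves $R_n$ in stage $n$, and $t\notin R_n$. So the augmenting path of stage $n$ avoids $R_n$. We deduce the following.
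\begin{enumerate}[label=(\roman*),nosep]
\item The edges of $P_n$ with head in $R_n$, and its head edges with tail in $R_n$, remain in $P_{n+1}$. Indeed, the former have their tails in $R_n+s$ by (A2), so no arc deleting one of these edges avoids $R_n$.
\item In the tail part of any $u\in R_n+s$, the span of $P$ does not shrink, since only exchanges and additions happen there.
\item $R_n\subseteq R_{n+1}$.
\end{enumerate}
For (iii) we check that the arcs inside $R_n$ survive. Edges added by Lemma \ref{step} are independent over $L_n$ and affect no arc. The edge of an arc (A1) stays unspanned, since the augmentation adds no edge through (A1) to its part. Arcs (A2) and (A3) survive by (i). For an arc (A4) with $\hd(h)\in R_n$, the circuits of the exchanges made in that part avoid $h$. So these exchanges preserve $\spa(P-h)$, and $h$ stays in the circuit of $g$.

Put $X=\{s\}\cup\bigcup_nR_n$. It is a cut and contains the heads of all frozen edges. We claim that each $e\in\out(X)$ is spanned by $P_n$ for all large $n$. If $e$ is not a source edge, then by (A1) it is spanned by $I_n$ for all large $n$. If $e$ is a tail edge, the claim follows from (ii), since otherwise $e$ would be frozen.

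Let $e$ be a head edge. For large $n$, let $D_n$ be the least subset of $A(\cQ_n)$ such that $P_n\cup D_n$ spans $e$. Exchanges preserve $\spa(P)$, additions keep $I$ independent, and $e$ stays spanned after the deletions. Hence $D_{n+1}\subseteq D_n$. An edge lying in all $D_n$ would be frozen and would have the same head as $e$. So $D_n$ is eventually empty, and the claim follows.

Let $B$ consist of the head edges of $\out(X)$ that lie in $P_n$ for all large $n$, together with a base of the tail edges of $\out(X)$. By the claim, (A3) and (i), $B$ spans $\out(X)$. Define
\[
F_n=\{h\in P_n:\hd(h)\in R_n\}\cup\{b\in B:\tl(b)\in R_n+s,\ b\in\spa(P_n)\}.
\]
These sets increase, and their union contains $B$. A head edge $b$ of the second set lies in $P_n$, because its circuit in $P_n$ would otherwise stay in $P$ for ever. A tail edge $b$ of the second set is spanned, by (A4), by edges of $P_n$ with head outside $R_n$. Thus $F_n$ is independent and spanned by $P_n$. In particular it is finite, and $F_n+e_0$ is independent. In each part $F_n$ has at most as many edges as $P_n$, so it has nonnegative excess at every vertex other than $s$.

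By induction on $n$, decompose $F_n$ into closed trails and trails from $s$. This can be done so that the closed trails of $F_{n-1}$ are kept and its other trails are only prolonged. Every edge of $B$ is then the last edge of a trail from $s$. These trails, together with the dead end $e_0$, form a hindrance on $X$, a contradiction.
\end{proof}

\begin{prop}\label{countable}
Every countable unhindered network has a solution.
\end{prop}
\begin{proof}
Apply Lemma \ref{key} repeatedly, each time to the rest of the previous state. Decompose $P$ into $s\to t$ trails, discarding closed trails, and attach these and $\cQ$ to the trails built so far. Choose the edges $e_0$ so that every source edge of $\cN$ is treated unless it is already spanned, and so that for every unfinished trail the token at its current end is treated at some time. Then every trail reaches $t$ after finitely many steps, and the resulting flow is a solution.
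\end{proof}

\subsection{Contracting an elementary submodel}\label{sec:models}
Let $\chi$ be a sufficiently large regular cardinal. For an elementary submodel $\fM$ with $\cN\in\fM$, write $\cN/\fM$ for $\cN/(A\cap\fM)$, and $\cN|\fM$ for the restriction to the vertices and edges in $\fM$. By elementarity, restriction to $\fM$ commutes with the contraction of a set belonging to $\fM$.

\begin{rem}\label{split}
If a wave $(X,\cW)$ belongs to $\fM$, then each trail of $\cW$ lies in $\fM$ or has no edge in $\fM$. The trails of the first kind form a saturating flow for $X\cap\fM$ in $\cN|\fM$. Those of the second kind form one for $X$ in $\cN/\fM$. For their independence, extend the inner edges to a base $B\in\fM$ of $K/\out(X)$, and note that $B\cap\fM$ spans $A\cap\fM$ in this matroid.
\end{rem}

A hindrance of $\cN|\fM$ need not come from a hindrance of $\cN$, so we need a second, stronger notion of being unhindered. A \emph{position} is a wave $(X,\cW)$ of a specified finite subnetwork $H$. It is \emph{extended} by a position $(X',\cW')$ on $H'\supseteq H$ if $X'\cap V(H)=X$ and $\cW\subseteq\cW'$. By recursion, a position has \emph{rank} at most $\alpha$ if there is a vertex or edge such that all extensions containing it have rank less than $\alpha$. Positions without a rank are \emph{viable}.

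\begin{prop}\label{viable}
Let $\fN\prec H(\chi)$ be countable with $\cN\in\fN$. A position in $\fN$ is viable if and only if it extends to a wave of $\cN|\fN$. Every wave of $\cN|\fN$ is the union of an increasing sequence of viable positions.
\end{prop}
\begin{proof}
A viable position has a viable extension containing any given vertex or edge, and if the data are in $\fN$, we find one in $\fN$. The union of a sequence of positions exhausting $\cN|\fN$ is a wave.

Conversely, fix a wave of $\cN|\fN$. Any finite portion of it can be completed to a position by adding finitely many of its trails. If one of these positions had a rank, take one of least rank. The witnessing vertex or edge can be chosen in $\fN$. Adding it to the portion gives a position of smaller rank, a contradiction.
\end{proof}

We call $\cN$ \emph{virtually unhindered} if no viable position has a dead end. Equivalently, $\cN|\fN$ is unhindered for one, and then for every, such $\fN$.

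\begin{lem}\label{reflect}
Let $\cN\in\fM\prec H(\chi)$ and $|\fM|\subseteq\fM$. If $\cN$ is unhindered, then so is $\cN/\fM$. If $\cN$ is virtually unhindered, then so is $\cN/\fM$.
\end{lem}

We call these the \emph{real} and the \emph{virtual} case. The proof takes the rest of this subsection, and its first half is common to both.

We may assume that $A\not\subseteq\fM$. Let $\kappa$ be the least ordinal in $\fM$ that is not a subset of $\fM$. It is a regular uncountable cardinal, $\fM\cap\kappa\in\kappa$ and $|\fM|<\kappa$. Fix a large regular $\theta\in\fM$ with $H(\theta)\in\fM$. A \emph{model} will mean a set $S\prec H(\theta)$ with $\cN,\kappa\in S$, $|S|<\kappa$ and $S\cap\kappa\in\kappa$. The models form a club in $[H(\theta)]^{<\kappa}$.

In the next two definitions, read ``viable position'' for ``wave'' in the virtual case.
\begin{itemize}[nosep]
\item A vertex $u$ is a \emph{dead end at $S$} if some wave of $\cN/S$ has a dead end at $u$.
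\item An \emph{option at $S$} is a circuit of $K/S$ that is independent in $K$ and consists of head exits of some wave of $\cN/S$. The common head of its edges lies in $S$.
\end{itemize}
Suppose that the conclusion of the lemma fails. Since $\fM\cap H(\theta)$ lies in every club that belongs to $\fM$, there is a dead end at stationarily many models. We shall construct a hindrance, in the real case in $\cN$ and in the virtual case in some $\cN|\fN$.

Let $U$ be the set of vertices that are dead ends at stationarily many models. Let $U^*$ consist of $U$ and those $v\neq t$ that, at stationarily many models, are the head of an option with at least two edges.

For a finite $F\subseteq A$, an \emph{$F$-chain} is a finite sequence $(S_1,J_1),\dots,(S_k,J_k)$ in which $F\subseteq S_1$, each $J_i$ is an option at $S_i$ and a circuit of $K/F$, and $S_i,J_i\in S_{i+1}$. Its \emph{value} is $r(F|J_1\cup\dots\cup J_k)$. Choose a club $\mathcal C_F$ for which the least value $\rho_F$ of an $F$-chain in $\mathcal C_F$ is as large as possible. The chains in $\mathcal C_F$ of value $\rho_F$ are \emph{optimal}. Every subclub of $\mathcal C_F$ contains an optimal chain. Fix one optimal chain $c_F$.

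By diagonal intersection there is a club $T$ of models $S$ with the following properties.
\begin{enumerate}[label=(T\arabic*),nosep]
\item The dead ends at $S$ that lie in $S$ belong to $U$. The heads of options at $S$ with at least two edges belong to $U^*+t$.
\item $S\in\mathcal C_F$ and $c_F\in S$ for every finite $F\subseteq A\cap S$.
\end{enumerate}
An \emph{$F$-supply} is an infinite sequence of optimal $F$-chains in $T$, each of which belongs to the models of the later ones.

\begin{prop}\label{absorb}
Let $J$ be an option at $S\in T$, and let $F\subseteq A\cap S$ be a finite set such that $J$ is a circuit of $K/F$. If $Y$ is the union of the options of an $F$-supply, then $y\in\spa((J-y)\cup Y)$ for every $y\in J$.
\end{prop}
\begin{proof}
We denote unions by juxtaposition. Let $Y_0$ be the edge set of $c_F$, and $Y_1,Y_2,\dots$ the edge sets of the chains of the supply. An option in a chain has the same rank over $F$ as over its model. Hence $r(Y_n|FY_0\dots Y_{n-1})=r(Y_n|F)$ for $n\ge1$.

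The numbers $r(J|FY_0\dots Y_n)$ do not increase, so for some $n\geq1$ adding $Y_n$ does not lower this rank. By symmetry, $r(Y_n|FY_0\dots Y_{n-1}J)=r(Y_n|F)$. Thus $r(Y_n|FY_0J)=r(Y_n|FY_0)$, that is,
\[ r(J|FY_0Y_n)=r(J|FY_0). \]
The chain $c_F$ followed by $(S,J)$ is an $F$-chain in $\mathcal C_F$. So $r(F|Y_0J)=\rho_F=r(F|Y_0)$, and therefore $r(J|Y_0)=r(J|FY_0)$. It follows that
\[ r(J|Y_0Y_n)\leq r(J|Y_0)=r(J|FY_0Y_n)\leq r(J|Y_0Y_n). \]
Equality gives $r(F|JY_0Y_n)=r(F|Y_0Y_n)$. The right side is $\rho_F$, because the two chains can be concatenated. Since $r(F|Y_n)=\rho_F$ as well, both $r(F|JY_n)$ and $r(F|(J-y)Y_n)$ equal $\rho_F$. Hence $r(y|(J-y)Y_n)=r(y|F(J-y)Y_n)=0$.
\end{proof}

Given a collection of options, say that $Z$ \emph{generates} $g$ if $g$ lies in the least $K$-flat containing $Z$ that is closed under deriving $y$ from $J-y$ for these options $J$. Then a finite subset of $Z$ in the part of $g$ generates $g$. If $(X,\cW)$ is a core of $\cN/S$ with $S\in T$, then (C1), (C2) and (T1) give:
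\begin{equation}\label{needs}
\begin{gathered}
X\cap S\subseteq U+s,\text{ and the exits of $\cW$ generate,}\\
\text{by options at $S$, all head edges of }\out(X)\setminus S.
\end{gathered}
\end{equation}

\begin{proof}[Proof of the real case]
Choose a continuous increasing chain $(S_\gamma)_{\gamma\leq\kappa}$ with $S_0=\varnothing$, and waves $(X_\gamma,\cW_\gamma)$ of $\cN/S_\gamma$ for $\gamma<\kappa$, so that the sequence of all choices up to $\gamma$ belongs to $S_{\gamma+1}$. For successor $\gamma$ we take $S_\gamma\in T$ and a core. For other $\gamma$ we take $X_\gamma=\{s\}$. By Lemma \ref{core} and bookkeeping we can arrange the following.
\begin{itemize}[nosep]
\item $\cW_1$ has a dead end, which we set aside for the end of the proof.
\item For each $u\in U\cap S_\kappa$, there are $\kappa$ many $\gamma$ such that $\cW_\gamma$ has a dead end at $u$.
\item For each finite $F\subseteq A\cap S_\kappa$ some $F$-supply occurs among the $S_\gamma$, and its option at $S_\gamma$ consists of exits of $\cW_\gamma$.
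\end{itemize}
By elementarity, the trails of $\cW_\gamma$ mentioned here can be taken in $S_{\gamma+1}$. Let $Y$ be the union of the options of these supplies, and put $X=\bigcup_{\gamma<\kappa}X_\gamma$. \emph{Layer} $\gamma<\kappa$ is $S_{\gamma+1}\setminus S_\gamma$, and layer $\kappa$ is the complement of $S_\kappa$.

For $\gamma\leq\kappa$, let $X^\gamma$ be the union of the $X_i$ with $i\leq\gamma$, $i<\kappa$. By Remark \ref{split} each of these $X_i$ is a wave of $\cN/S_\gamma$. Apply Lemma \ref{union} to them, with $X_\gamma$ first if $\gamma<\kappa$, to get a saturating $X^\gamma$-flow $\cW^\gamma$ of $\cN/S_\gamma$. For $\gamma<\kappa$ we choose the ordering and the flow in $S_{\gamma+1}$.

Keep the trails of $\cW^\gamma$ that lie in layer $\gamma$. Delete their exits, except for head edges of $\out(X)$. The trails kept from all layers form an $X$-flow $\cW$. Indeed, suppose that a circuit consists of inner edges of $\cW$ and edges of $\out(X)$, and let $\gamma$ be the highest layer of its inner edges. Then it contradicts the independence of the inner edges of $\cW^\gamma$ over $S_\gamma\cup\out(X^\gamma)$. We now add exits to $\cW$.

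\emph{Tail edges at $u\in X$.} We append a base of the edges of $\out(X)$ in this part. For $u\neq s$ we must check that enough trails end at $u$.
\begin{itemize}[nosep]
\item If $u\notin S_\kappa$, then $\cW^\kappa$ provides them.
\item If $u\in U\cap S_\kappa$, then $\cW^\kappa$ provides as many as the rank over $S_\kappa$. There are $\kappa$ further dead ends at $u$, and we can leave $\kappa$ of them unused.
\item Let $u\notin U$ lie in layer $\delta<\kappa$. By \eqref{needs}, $u\in X^\delta$. Fewer than $\kappa$ trails of $\cW^\delta$ meet $u$, since otherwise Remarks \ref{split} and \ref{easy}(c) would make $u$ a dead end at every model containing $S_\delta$, $X^\delta$ and $\cW^\delta$. So all these trails lie in $S_{\delta+1}$ and were kept. The tail part of $u$ is disjoint from $S_\delta$, so their deleted exits span the edges of $\out(X)$ in it.
\end{itemize}

\emph{Head edges.} Using the dead ends at $U$, append every unused head edge of $\out(X)\cap S_\kappa$ with tail in $U$. The edges of $Y\cap\out(X)$ are already exits, by Lemma \ref{union}(a). We show that every head edge $g\in\out(X)$ is now spanned by exits. Let $g$ lie in layer $\gamma$. If $\tl(g)\notin X^\gamma$, then $\tl(g)\in X_i\cap S_i\subseteq U+s$ for some $i>\gamma$, so $g$ is an exit.

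Otherwise we use induction, first on $\gamma$ and then on the block of $\tl(g)$ in the ordering used for $\cW^\gamma$. Let this be the block of $X_i$. By \eqref{needs}, $g$ is generated by a finite set $Z$ of exits of $\cW_i$ with the same head. If $\gamma<\kappa$, we may take $Z\subseteq S_{\gamma+1}$. By Proposition \ref{absorb}, $g\in\spa(Z\cup Y)$, and only edges of $Y$ with the same head are needed. Each edge of $Z$ lies in a lower layer, or has its tail in an earlier block, or is an exit of $\cW$ by Lemma \ref{union}(a). So $g$ is spanned by exits.

We have obtained a saturating $X$-flow of $\cN$, and the dead end set aside makes it a hindrance.
\end{proof}

In the virtual case the available waves do not split along models. We first use artificial edges, and replace them at the end.

\begin{proof}[Proof of the virtual case]
Take a countable $\fN\prec H(\chi)$ containing all the objects defined so far, and put $\cN'=\cN|\fN$ and $U'=U^*\cap\fN$. Below, all models are in $T\cap\fN$, and generation refers to options in $\fN$ at these models. A \emph{gadget} is a triple $(S,X_0,\cW_0)$, where $(X_0,\cW_0)$ is a core of $\cN'/S$. By Proposition \ref{viable}, \eqref{needs} holds for gadgets within $\cN'$. Let $X$ be the union of the sets $X_0\cup U'$ over all gadgets.

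Form $\cN^+$ from $\cN'$ as follows.
\begin{itemize}[nosep]
\item Add countably infinitely many tokens at every vertex of $U'$.
\item For each one-edge option $\{g\}$ with head $v\notin U'+t$, add a head edge from $s$ to $v$ that is parallel to $g$ in the matroid. We call it the \emph{copy} of $g$.
\item Turn all edges entering $t$ into matroid loops. Generation still refers to $K$.
\end{itemize}

Let $(S,X_0,\cW_0)$ be a gadget. Let $Z$ be a finite set of edges of $\cN^+$, each of which is a token, an edge in $S$, or the copy of an edge in $S$. Then $X_0\cup U'$ is a wave of $\cN^+/Z$. To get its flow from $\cW_0$, delete the exits entering $U'$, and choose the tail exits at the vertices of $X_0\setminus S$ anew by Remark \ref{easy}(a). Then add, as exits, all unused edges outside $Z$ that leave $X_0\cup U'$ from $U'+s$, preceded by fresh tokens where necessary.

This flow is saturating. Every other edge of the cut has its tail outside $S$. If it is a head edge with head $v\neq t$, then it is generated by exits. By (T1) all options with head $v$ have one edge, and their copies are exits or lie in $Z$. Moreover, the exits together with $Z$ generate all edges from $X_0\cup U'$ to $t$.

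Call a saturating $X$-flow of $\cN^+$ \emph{good} if its exits generate all edges from $X$ to $t$. Apply Lemma \ref{union} to the waves just constructed, with $Z=\varnothing$. By part (a) and induction on the blocks, the result is good.

Now let $\cF$ be a finite subset of a good flow $\cW$, and let $(S,X_0,\cW_0)$ be a gadget such that $Z=A(\cF)$ is as above. In $\cN^+/Z$ apply Lemma \ref{union} to $X_0\cup U'$ and $(X,\cW\setminus\cF)$, in this order, and then put $\cF$ back. The result is a good flow containing $\cF$. By part (b) we can make it contain, in addition, any one of the following, if $\cW_0$ provides it.
\begin{enumerate}[nosep]
\item A given dead end of $\cW_0$.
\item A trail ending at $v\in U'$ with an edge of an option of size at least two. This edge is independent over $S$, so we can keep it as an inner edge of the first wave.
\item The trails ending in an option with head $t$.
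\item The trail ending in a one-edge option $\{g\}$ with head outside $U'+t$, with $g$ deleted. The copy of $g$ makes this exit unnecessary.
\end{enumerate}

We use this to build an increasing sequence of finite sets $\cF_n$, each contained in a good flow. Suitable gadgets exist, with $S$ containing any given finite subset of $H(\theta)\cap\fN$, by elementarity, Proposition \ref{viable} and Lemma \ref{core}. For the successive options of a chain $(S_i,J_i)$, we choose a viable position witnessing $J_i$ in $S_{i+1}\cap\fN$, so that the trails just added lie in the next model. By bookkeeping, $\cF=\bigcup_n\cF_n$ can be given the following properties.
\begin{itemize}[nosep]
\item It is a saturating $X$-flow of $\cN^+$ and it is good. Each edge of $\out(X)$ requires only finitely many trails of the current good flow.
\item It has a dead end within $\cN'$ that we set aside, and infinitely many dead ends within $\cN'$ at every vertex of $U'$.
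\item For every finite $F\subseteq A\cap\fN$ there is an $F$-supply whose options with head outside $U'$ have been treated as in 3 and 4.
\end{itemize}
Let $Y$ be the union of the options of these supplies.

It remains to remove the artificial edges. Replace the tokens by distinct dead ends within $\cN'$. By Proposition \ref{absorb}, the exits entering $t$ span in $K$ all edges from $X$ to $t$. Let $v\notin U'+t$, and let $Y_v$ be the set of edges of $Y$ entering $v$. Each of them has its own dead end at its tail, and by Proposition \ref{absorb} they span all copies entering $v$.

If $v\notin X$, discard these copies and append the unused edges of $Y_v$. If $v\in X$, let $H$ be the set of head edges of $\cN'$ entering $v$ that $\cF$ uses. A base of $Y_v$ over $H$ has at least as many elements as there are used copies entering $v$. Replace those copies by distinct edges of this base, preceded by their dead ends.

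The result is a hindrance of $\cN'$. This contradiction completes the proof of Lemma \ref{reflect}.
\end{proof}

\subsection{Completing the proof}\label{sec:end}

\begin{lem}\label{induction}
Let $\mathcal K$ be the class of unhindered networks or the class of virtually unhindered networks. Suppose that $\cN|\fN$ has a solution whenever $\cN\in\mathcal K$ and $\cN\in\fN\prec H(\chi)$ with $\fN$ countable. Then every network in $\mathcal K$ has a solution.
\end{lem}
\begin{proof}
We prove the following by induction on the infinite cardinal $\lambda$. For every $\cN\in\mathcal K$ and every $Z\subseteq H(\chi)$ with $|Z|\leq\lambda$, there is an $\fM\prec H(\chi)$ of size $\lambda$ that contains $\cN$ and all elements of $Z\cup\lambda$, and for which $\cN|\fM$ has a solution. Taking $Z=V\cup A$ then proves the lemma. For $\lambda=\aleph_0$ this is the hypothesis.

Let $\lambda>\aleph_0$ and $Z\subseteq\{z_\alpha:\alpha<\lambda\}$. We build a continuous increasing chain $(\fM_\alpha)_{\alpha<\lambda}$ with $|\fM_\alpha|=|\alpha|+\aleph_0$ and $\alpha\subseteq\fM_\alpha$. Start with a countable $\fM_0\ni\cN$. Given $\fM_\alpha$, Lemma \ref{reflect} shows that $\cN/\fM_\alpha\in\mathcal K$. The induction hypothesis for this network gives $\fM_{\alpha+1}\supseteq\fM_\alpha\cup\{z_\alpha,\alpha\}$ and a solution of $(\cN/\fM_\alpha)|\fM_{\alpha+1}$.

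Take the union of these solutions and a solution of $\cN|\fM_0$. It is independent, because each of them is independent over all earlier edges. By induction on $\alpha$ it spans $\out(s)\cap\fM_\alpha$. So $\fM=\bigcup_\alpha\fM_\alpha$ is as required.
\end{proof}

By Proposition \ref{countable} and Lemma \ref{induction}, every virtually unhindered network has a solution. Applying this in the reverse direction gives the hypothesis of Lemma \ref{induction} for the other class.

\begin{lem}\label{boot}
If $\cN$ is unhindered and $\fN\prec H(\chi)$ is countable with $\cN\in\fN$, then $\cN|\fN$ has a solution.
\end{lem}
\begin{proof}
Let $Y$ be the union of the cuts of all viable positions of $\cN^{\mathrm{op}}$. Then $Y\in\fN$. By Proposition \ref{viable} and Lemma \ref{union}, $Y\cap\fN$ is the largest wave of $\cN^{\mathrm{op}}|\fN$. By elementarity, the restriction of $(\cN^{\mathrm{op}})^Y$ to $\fN$ is isomorphic to $(\cN^{\mathrm{op}}|\fN)^{Y\cap\fN}$, which is unhindered by Lemma \ref{quot}(c). So $(\cN^{\mathrm{op}})^Y$ is virtually unhindered and has a solution. By Lemma \ref{quot}(a), $X=V\setminus Y$ is a wave of $\cN$.

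Take an independent saturating $X$-flow $\cW\in\fN$. Since $\cN$ is unhindered, $\cW$ has no dead end and spans $\out(s)$. The trails of $\cW$ in $\fN$ form a saturating flow for $X\cap\fN$ in $\cN|\fN$ with the same two properties. As $Y\cap\fN$ is a wave of $\cN^{\mathrm{op}}|\fN$, Lemma \ref{quot}(a) and (b) give a solution of $\cN|\fN$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemmas \ref{induction} and \ref{boot}, every unhindered network has a solution. Given any network $\cN$, let $X$ be its largest wave. Then $\cN^X$ is unhindered by Lemma \ref{quot}(c), so it has a solution. Lemma \ref{quot}(b) gives Proposition \ref{normal}, and hence the theorem.
\end{proof}

\begin{rem}
The assumption that the matroids are finitary cannot simply be dropped. For general infinite matroids, the counterexample of \cite{openai} refutes Theorem \ref{main} already for two vertices joined by countably many edges.
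\end{rem}

\end{document}
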